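\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\e}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\tM}{\widetilde{M}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title{Power-Saving Superconcentration\\ in Spin Glasses on Arbitrary Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider an Ising spin glass on $N$ vertices with no external field, whose independent centered couplings have variances that are at most $\delta$ and add up to at most one at each vertex. Under a third moment assumption, we prove that the free energy and the ground state energy have variance $O(N\delta^{1/40})$, uniformly in the temperature and in the graph. For the Sherrington-Kirkpatrick model with general disorder, this replaces the logarithmic gains of Chatterjee and of Chen and Lam by a power of $N$. The same bound holds for the bipartite model and for all multi-species models, convex or not. For the Edwards-Anderson model it gives superconcentration and bond chaos at a rate polynomial in the dimension. The proof does not use the Parisi formula. For symmetric disorder it applies to every convex gauge invariant function that is Lipschitz in the cut norm.
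\end{abstract}

\section{Introduction and main results}

Let $V=\{1,\ldots,N\}$. We write $e=jk$ for an unordered pair of distinct vertices. Fix $0<\delta\leq1$ and weights $a_e\geq0$ such that
\begin{align}\label{eq:weights}
\sum_{k\neq j}a_{jk}^2\leq 1\quad\text{for all }j,\qquad a_e^2\leq\delta\quad\text{for all }e.
\end{align}
The disorder is a family $h=(h_e)$ of independent random variables with
\begin{align}\label{eq:moments}
\e h_e=0,\qquad \e h_e^2=1,\qquad \e|h_e|^3\leq\kappa .
\end{align}
Note that $\kappa\geq1$. The spin glass with couplings $J_e=a_eh_e$ has the Hamiltonian
\[
-H_N(\sigma)=\sum_{j<k}J_{jk}\sigma_j\sigma_k,\qquad\sigma\in\{-1,1\}^N.
\]
Its free energy at inverse temperature $\beta>0$ and its ground state energy are
\[
F_N(\beta)=\frac1\beta\log\sum_\sigma e^{-\beta H_N(\sigma)},\qquad F_N(\infty)=\max_\sigma\bigl(-H_N(\sigma)\bigr).
\]
The choice $a_e^2=1/N$ gives the Sherrington-Kirkpatrick (SK) model. Block constant weights give the bipartite and multi-species models. Taking $a_e^2=1/d$ on the edges of a graph of maximum degree $d$, and $a_e=0$ elsewhere, gives the Edwards-Anderson (EA) model.

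In all these cases the Efron-Stein inequality yields $\Var(F_N(\beta))\leq N/2$. Chatterjee \cite{C09,C14} discovered that this is the wrong order for the Gaussian SK model. He proved the bound $C(\beta)N/\log N$ and showed that such \emph{superconcentration} is equivalent to chaos in disorder. Chen, Handschy and Lerman \cite{CHL} obtained $o(N)$ for the ground state. Chen and Lam \cite{CL} then showed that superconcentration at positive temperature holds for every centered disorder with a finite third moment, with the rate $N/\log N$ under a regularity assumption on its law. A logarithm is the natural limit of the interpolation in \cite{C09,CL}, whereas the true gain was expected to be a power of $N$.

For the Gaussian SK model this expectation has been confirmed. The fluctuations are of order one when $\beta<1$ \cite{ALR}, and the variance is $\frac16\log N+O(1)$ at $\beta=1$ \cite{DH}. For $1<\beta\leq\infty$, Aronow and Lopatto \cite{AL} placed the variance between the orders $N^{4/15}$ and $N^{7/15}$, using a quantitative Parisi formula and the structure of the Parisi measure. The preprints \cite{OAI} identify the order $N^{1/3}$ for fixed $1<\beta<\infty$. These results concern one model with one disorder. For non-convex models such as the bipartite one, even the limiting free energy was found only recently \cite{CIM}, and we know of no power saving at low temperature. For the EA model in high dimension, the mean free energy is known to approach that of the SK model (see \cite{EA} and the references there), but this says nothing about its fluctuations.

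We show that a power saving is a universal phenomenon, which depends neither on the geometry, nor on the temperature, nor on the law of the disorder. Throughout the paper, $K$ denotes an absolute constant that may change from line to line.

\begin{theorem}\label{thm1}
Assume \eqref{eq:weights} and \eqref{eq:moments}. For all $N\geq2$ and $0<\beta\leq\infty$,
\[
\Var(F_N(\beta))\leq K\kappa N\delta^{1/40}.
\]
\end{theorem}

The second result isolates the properties of the free energy that are responsible for this bound. We identify $J=(J_e)$ with a symmetric matrix with zero diagonal and define its cut norm by
\[
\|J\|_\square=\frac12\max_{x,y\in\{-1,1\}^N}\sum_{j,k}J_{jk}x_jy_k.
\]
A real function $\Phi$ of such matrices is \emph{gauge invariant} if $\Phi((x_jJ_{jk}x_k)_{j,k})=\Phi(J)$ for every $x\in\{-1,1\}^N$. As a function of $J$, $F_N(\beta)$ is convex and gauge invariant, and it satisfies
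\begin{align}\label{eq:lip}
|\Phi(J)-\Phi(J')|\leq\|J-J'\|_\square\quad\text{for all }J,J'.
\end{align}

\begin{theorem}\label{thm2}
Assume \eqref{eq:weights} and \eqref{eq:moments}, and that each $h_e$ has a symmetric law. If $\Phi$ is convex, is gauge invariant and satisfies \eqref{eq:lip}, then
\[
\Var(\Phi(J))\leq K\kappa N\delta^{1/40}.
\]
\end{theorem}

Our last result is chaos in disorder. For $t\geq0$, let $h^t$ be obtained from $h$ by resampling each entry independently with probability $1-e^{-t}$. Let $\la\cdot\ra_t$ be the average over $\sigma$ and $\tau$ drawn independently from the Gibbs measures of $h$ and $h^t$. At $\beta=\infty$, the Gibbs measure is the uniform measure on the ground states. Define the bond overlap
\[
Q(\sigma,\tau)=\frac2N\sum_{j<k}a_{jk}^2\,\sigma_j\sigma_k\tau_j\tau_k .
\]

\begin{theorem}\label{thm3}
Assume \eqref{eq:weights} and \eqref{eq:moments}. For all $N\geq2$, $0<\beta\leq\infty$ and $t\geq0$,
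\[
0\leq\e\la Q(\sigma,\tau)\ra_t\leq K\kappa\,\delta^{1/40}+2\exp\Bigl(-\frac t2\,\delta^{-1/40}\Bigr).
\]
\end{theorem}

We make some comments on the form of these bounds.

\begin{remark}\label{rem:lower}
A power of $\delta$ is the most that one can gain. Take Gaussian disorder, $\beta=\infty$, and $a_e^2=1/d$ on the edges of any $d$-regular graph. Aligning the spins one at a time with the field of the earlier ones gives $\e F_N(\infty)\geq N/\sqrt{2\pi}$. By homogeneity and integration by parts, $\sum_e\e(h_e^2-1)F_N(\infty)=\e F_N(\infty)$. Since there are $Nd/2$ edges, the Bessel and Cauchy-Schwarz inequalities give
\[
\Var(F_N(\infty))\geq\frac{(\e F_N(\infty))^2}{Nd}\geq\frac{N}{2\pi d}.
\]
See \cite[Theorem 1.8]{C09} for a lower bound at positive temperature.
\end{remark}

\begin{remark}
We do not expect the exponent $1/40$ to be sharp, and for the Gaussian SK model the bounds in \cite{AL,OAI} are much stronger. Gauge invariance cannot be dropped, since the SK model in an external field has variance of order $N$ \cite{CDP}.
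\end{remark}

Here are four applications.

\begin{example}[SK model]
In \cite{CL} the Hamiltonian is $N^{-1/2}\sum_{j,k}h_{jk}\sigma_j\sigma_k$ with $N^2$ i.i.d.\ standardized entries. Combine the terms $(j,k)$ and $(k,j)$, and note that the diagonal only adds an independent variable of variance one. Theorem \ref{thm1} then bounds the variance of the logarithm of the partition function by $K\beta^2\,\e|h_{12}|^3N^{39/40}$. No regularity of the law is needed.
\end{example}

\begin{example}[Non-convex models]
If $a_e^2\leq C/N$ for all $e$, then after rescaling we get $\Var(F_N(\beta))\leq KC\kappa N^{39/40}$. This covers every multi-species model with pair interactions. For instance, if $G$ is an $n\times n$ matrix with independent entries satisfying \eqref{eq:moments}, then the bipartite ground state energy $\max_{x,y\in\{-1,1\}^n}x^{\mathsf T}Gy$ has variance at most $K\kappa n^{2-1/40}$.
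\end{example}

\begin{example}[EA model]
On any graph of maximum degree $d$, the variance per site is at most $K\kappa d^{-1/40}$, whatever the volume. Chatterjee \cite[Theorem 1.6]{C09} proved that the bond overlap does not tend to zero with the volume when the degree is bounded. Theorem \ref{thm3} shows that this stability disappears in high dimension. Resampling a fraction $d^{-1/80}$ of the couplings makes the expected bond overlap $O(\kappa d^{-1/40})$, even for ground states. Kac and other spread-out models are covered in the same way.
\end{example}

\begin{example}[Vector and quantum spins]
Let the spins have a symmetric prior on the unit ball of $\R^n$ and interact through $\sum_{j<k}J_{jk}\,\sigma_j\cdot\sigma_k$. By Grothendieck's inequality, the free energy and the ground state energy satisfy \eqref{eq:lip} up to an absolute factor, so Theorem \ref{thm2} applies uniformly in $n$. It also applies to the transverse field model
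\[
\Phi(J)=\frac1\beta\log\Tr\exp\Bigl(\beta\sum_{j<k}J_{jk}\sigma^z_j\sigma^z_k+\beta\sum_jb_j\sigma^x_j\Bigr),
\]
where gauge invariance comes from conjugation by the Pauli matrices $\sigma_j^x$.
\end{example}

\noindent{\bf Proof Sketch.} Expand the free energy in the monomials $\prod_{e\in S}h_e$ and regard each $S$ as a graph. The graphs with more than $D$ edges contribute $O(N/D)$ to the variance. We must show that the smaller ones contribute little when $D$ is a small power of $1/\delta$. For symmetric disorder, gauge invariance implies that $S$ has no leaves. A non-backtracking random walk on $S$ therefore never stops, and it returns to its starting vertex within $4D$ steps with probability at least $1/2$.

We then show that such returns carry little spectral weight. One step of the walk is a linear operator $\cU$ on arrays of functions of the disorder. We construct a seminorm $\|\cdot\|_*$ that vanishes on the array describing the start of the walk and dominates the weight of the returns. The main estimate, Lemma \ref{lem:step}, says that $\cU$ increases this seminorm by only a small \emph{additive} error. It has two ingredients. The first is the symmetry of second derivatives. The second is a law of large numbers in the trace norm, which holds because \eqref{eq:lip} forces the gradient at a typical vertex to lie close to a space of low dimension. Since the errors add rather than multiply, the walk can be followed for polynomially many steps, and this is the source of the power saving. For asymmetric disorder, a Lindeberg argument shows that graphs with leaves have small weight.

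\medskip

\noindent{\bf Spectral Methods in Other Settings.} The study of a function through the geometry of its spectral sets comes from the theory of noise sensitivity, see \cite{GS}. Chatterjee \cite{C23} used the parity constraint imposed by gauge invariance to prove site chaos in the EA model, and Chen, Kim and Sen \cite{CKS} extended this to other sparse models. There, parity forces the spectral graph of $\la\sigma_j\sigma_k\ra$ to contain a path from $j$ to $k$, so the graph is large when $j$ and $k$ are far apart. This gives no information for adjacent vertices, which are the ones that determine the variance. We have not seen the walk and the seminorm below in the literature.

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

\subsection{Some auxiliary lemmas}

Let $\Phi$ be a convex function satisfying \eqref{eq:lip}, and regard $F=\Phi(J)$ as a function of $h\in\R^{\binom N2}$. Neither gauge invariance nor symmetry of the disorder is used before Section \ref{sec:proof}. Let $m=(m_e)$ be a measurable subgradient of $F$, of the form $m_e=a_e\Gamma_e$ with $\Gamma$ a subgradient of $\Phi$. By \eqref{eq:lip},
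\begin{align}\label{eq:subgrad}
\sum_e\Gamma_eB_e\leq\|B\|_\square\quad\text{for every }B=(B_e),
\end{align}
and in particular $|m_e|\leq a_e$.

Write $\e_e$ for integration in $h_e$, and set
\[
\partial_e\varphi=\e_e(h_e\varphi),\qquad\partial_e^*\varphi=h_e\,\e_e\varphi,\qquad\Pi_e=I-\e_e-\partial_e^*\partial_e.
\]
Thus $\partial_e$ extracts the linear coefficient in $h_e$, $\partial_e^*$ is its adjoint in $L^2$, and $\Pi_e$ is the orthogonal projection on the part that is not affine in $h_e$. The resampling semigroup is
\[
P_t=\prod_e\bigl(e^{-t}I+(1-e^{-t})\e_e\bigr),
\]
and it satisfies $\partial_eP_t=e^{-t}P_t\partial_e$ and $P_t\partial_e^*=e^{-t}\partial_e^*P_t$. The first lemma says that $F$ is almost affine in each variable.

\begin{lemma}\label{lem:lin}
We have $|\partial_eF|\leq a_e$. Moreover, with $\Delta_e=\partial_eF-m_e$,
\[
\sum_e\e\Delta_e^2+\sum_e\e(\Pi_eF)^2\leq K\kappa N\delta^{1/4}.
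\]
\end{lemma}

\begin{proof}
Since $F$ is $a_e$-Lipschitz in $h_e$, its variance in this variable is at most $a_e^2$, which gives the first claim. Let $F'$ and $m'$ be the values of $F$ and $m$ after $h_e$ is replaced by an independent copy $h_e'$. Put
\[
\zeta_e=F-F'-(h_e-h_e')m_e,\qquad q_e=(h_e-h_e')(m_e-m_e').
\]
Convexity gives $|\zeta_e|\leq q_e\leq2a_e|h_e-h_e'|$. By \eqref{eq:subgrad},
\[
\sum_e\e q_e=2\sum_e\e h_em_e\leq2\,\e\|J\|_\square\leq KN.
\]
The last bound follows from symmetrization: given $J$, the symmetrized cut norm is a maximum of $4^N$ subgaussian variables with variance proxy $\sum_eJ_e^2$, and $\sum_e\e J_e^2\leq N/2$. Also $\sum_e\e q_e^3\leq K\kappa N\delta^{1/2}$. The Cauchy-Schwarz inequality now gives $\sum_e\e\zeta_e^2\leq K\kappa N\delta^{1/4}$.

Finally, integrating $h_e'\zeta_e$ in $h_e'$ gives $-\Delta_e$, so $\e\Delta_e^2\leq\e\zeta_e^2$. For fixed $h$, $F'+\zeta_e$ is affine in $h_e'$, so $\e(\Pi_eF)^2\leq\e\zeta_e^2$.
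\end{proof}

A \emph{contraction} is a matrix or an operator of norm at most one. For a vertex $j$, let $\cN_j=\sum_{k\neq j}(I-\e_{jk})$, and let $\cN_j^{-1}$ be its inverse, extended by zero on its kernel. For a matrix $Z$ indexed by $V\setminus\{j\}$, define
\[
T_j^Z=\cN_j^{-1}\sum_{k,l\neq j}Z_{kl}\,\partial_{jk}^*\partial_{jl}.
\]
This operator acts only on the variables $(h_{jk})_{k\neq j}$. The representations used in the next proof follow an idea of Ivanisvili, van Handel and Volberg \cite{IVV}.

\begin{lemma}\label{lem:T}
If $Z$ is a contraction, then $T_j^Z$ is a contraction on $L^2$. If $\varphi$ is a function of $(h_{jk})_{k\neq j}$ with $|\varphi|\leq1$, and $D\geq1$, then
\[
\e\bigl|T_j^ZP_{1/D}\varphi\bigr|^3\leq K\kappa D^{1/2}.
\]
\end{lemma}

\begin{proof}
We drop $j$ from the notation. Write $\nabla\varphi=(\partial_k\varphi)_k$ and $\nabla^*v=\sum_k\partial_k^*v_k$. The operator $\nabla^*Z\nabla$ preserves each eigenspace of $\cN$. On the eigenspace with eigenvalue $n$ we have $\e|\nabla\varphi|^2\leq n\,\e\varphi^2$, so its norm there is at most $n$. This proves the first claim. It also shows that $\nabla^*Z\nabla$ commutes with $P_u=e^{-u\cN}$, and hence
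\begin{align}\label{eq:Tint}
T^ZP_{1/D}\varphi=2\int_{1/(2D)}^\infty P_u\nabla^*Z\nabla P_u\varphi\,du.
\end{align}
Let $p=1-e^{-u}$, and let $\rho_k$ be the indicator that the $k$th variable is resampled in $h^u$. Then
\[
\partial_kP_u\varphi=\frac{e^{-u}}p\,\e\bigl[\rho_kh_k^u\,\varphi(h^u)\,\big|\,h\bigr],\qquad
P_u\nabla^*v=\frac{e^{-u}}p\,\e\Bigl[\sum_k\rho_kh_k\,v_k(h^u)\,\Big|\,h\Bigr].
\]
Given $h$, the variables $\rho_kh_k^u$ are orthogonal with second moment $p$. By Bessel's inequality, $|\nabla P_u\varphi|\leq p^{-1/2}$ pointwise. The variables $\rho_kh_k$ are independent and centered, they are independent of $h^u$, and their absolute third moments are at most $p\kappa$. The Marcinkiewicz-Zygmund inequality therefore gives
\[
\|P_u\nabla^*v\|_{L^3}\leq K\kappa^{1/3}e^{-u}p^{-2/3}\sup|v|.
\]
The integrand in \eqref{eq:Tint} thus has $L^3$ norm at most $K\kappa^{1/3}e^{-u}p^{-7/6}$. The integral of this bound is at most $K\kappa^{1/3}D^{1/6}$.
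\end{proof}

The last lemma is an approximate version of the Douglas factorization \cite{Dou}. We write $\|\cdot\|_{\HS}$ and $\|\cdot\|_{\rm tr}$ for the Hilbert-Schmidt and trace norms, and $B_+$ for the positive part of a symmetric matrix $B$.

\begin{lemma}\label{lem:douglas}
Let $X,Y$ be $n\times p$ matrices. There is an $n\times n$ contraction $Z$, depending measurably on $(X,Y)$, such that
\[
\|Y-ZX\|_{\HS}^2\leq\Tr\,(Y^{\mathsf T}Y-X^{\mathsf T}X)_+.
\]
\end{lemma}

\begin{proof}
Let $R=(Y^{\mathsf T}Y-X^{\mathsf T}X)_+$ and $G=X^{\mathsf T}X+R$, so that $Y^{\mathsf T}Y\preceq G$. With inverses taken on the range of $G$, the matrices $XG^{-1/2}$, $YG^{-1/2}$ and $R^{1/2}G^{-1/2}$ are contractions. Hence $Z=YG^{-1}X^{\mathsf T}$ is a contraction, and $Y-ZX=YG^{-1}R$ has Hilbert-Schmidt norm at most $\|R^{1/2}\|_{\HS}$.
\end{proof}

\subsection{Main controls}

Fix an integer $1\leq D\leq\delta^{-1/2}$. For a set $S$ of pairs, let $\chi_S=\prod_{e\in S}h_e$ and $\widehat F(S)=\e F\chi_S$. We view $S$ as a graph whose vertices are the endpoints of its edges. Let $d_S(j)$ be the degree of $j$ in $S$, and let $\ell(S)$ be the number of leaves. Our aim is to bound the first of the two sums
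\[
W_D=\sum_{|S|\leq D}|S|\,\widehat F(S)^2,\qquad\Lambda_D=\sum_{|S|\leq D}\ell(S)\,\widehat F(S)^2
\]
in terms of the second.

\paragraph{The seminorm.} Enlarge the probability space by independent uniform signs $\xi_1,\ldots,\xi_N$, which will record where the walk starts. The \emph{variables at $j$} are $\xi_j$ and $(h_{jk})_{k\neq j}$. An \emph{array} is a family $A=(A_{jk})_{j\neq k}$ of square integrable functions of $(h,\xi)$, indexed by ordered pairs. We set
\[
(A,B)=\sum_{j\neq k}\e A_{jk}B_{jk},\qquad\|A\|^2=(A,A).
\]
A family indexed by unordered pairs is regarded as a symmetric array. The smoothed gradient $M_{jk}=P_{1/D}\partial_{jk}F=e^{1/D}\partial_{jk}P_{1/D}F$ satisfies
\begin{align}\label{eq:M}
|M_{jk}|\leq a_{jk},\qquad\|M\|^2\leq N,\qquad\partial_{ji}M_{jl}=\partial_{jl}M_{ji}.
\end{align}
Call $Z=(Z^j)_{j\in V}$ \emph{admissible} if each $Z^j$ is a random contraction indexed by $V\setminus\{j\}$ that is a function of the variables not at $j$. Put $(ZB)_{jk}=\sum_lZ^j_{kl}B_{jl}$, so that $\|ZB\|\leq\|B\|$, and define
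\[
\|A\|_*=\sup\bigl\{(A,ZM):Z\text{ admissible}\bigr\}.
\]

\paragraph{The walk operator.} Let $\cA$ be the space of arrays of the form
\[
A_{jk}=\sum_{S\ni jk,\ |S|\leq D}c_S(j,k)\,\chi_{S\setminus\{jk\}},
\]
where each $c_S(j,k)$ is a linear combination of $\xi_1,\ldots,\xi_N$. For $A\in\cA$, define
\[
(\cU A)_{jk}=\sum_{i\neq j}\partial_{ji}^*\partial_{jk}\cN_j^{-1}A_{ij}.
\]
The term $i=k$ vanishes because $A_{kj}$ does not depend on $h_{jk}$. Evaluating the other terms on monomials, we see that $\cU A$ belongs to $\cA$ and has the coefficients
\begin{align}\label{eq:walk}
\frac1{d_S(j)-1}\sum_{i\neq k:\ ij\in S}c_S(i,j),
\end{align}
understood as zero if $d_S(j)=1$. By Jensen's inequality, $\|\cU A\|\leq\|A\|$. If $Z$ is admissible, the entries of $Z^j$ commute with all the operators acting at $j$. Taking adjoints and using the last identity in \eqref{eq:M}, we obtain
\begin{align}\label{eq:adjoint}
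(\cU A,ZM)=\sum_{j\neq i}\e\Bigl[A_{ij}\,\cN_j^{-1}\sum_{k,l}Z^j_{kl}\,\partial_{jk}^*\partial_{ji}M_{jl}\Bigr]
=\sum_{j\neq i}\e\bigl[A_{ij}\,T_j^{Z^j}M_{ji}\bigr].
\end{align}

\paragraph{Colorings.} To create independence between vertices, we color them with $L$ colors. Let
\[
L=\lfloor D^{4/7}\delta^{-1/7}\rfloor,\qquad\theta=(\delta L)^{1/6}\leq1.
\]
A coloring is a partition of $V$ into possibly empty sets $V_1,\ldots,V_L$. Fix two colors $r\neq s$. Let $\cG_{rs}$ be generated by the variables that are not at any vertex of $V_r\cup V_s$, and put
\[
Y_j=\bigl(\xi_j,(h_{ji})_{i\notin V_r\cup V_s}\bigr),\qquad j\in V_r\cup V_s.
\]
These vectors are independent of one another and of $\cG_{rs}$. For an array $A$, define
\[
\tA_{jk}=\e[A_{jk}\mid\cG_{rs},Y_j,Y_k],\qquad j\in V_r,\ k\in V_s,
\]
and set $\tA_{jk}=0$ when $j$ and $k$ have the same color. The map $A\mapsto\tA$ is an orthogonal projection, and $\tM$ is symmetric.

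Whenever we work with a given pair of colors, we condition on $\cG_{rs}$ and write $\e'$ for the conditional expectation. Let $\cH_j$ be the $L^2$ space of the law of $Y_j$, with norm $|\cdot|$ and inner product $x\cdot y$. The dependence of $Y_j$, $\cH_j$ and $\e'$ on the pair of colors is left implicit. If $B$ is a function of $(Y_j,Y_k)$, we denote by $B^{(j)}$ the element of $\cH_j$ obtained by leaving $Y_j$ free. It is a random vector that depends on $Y_k$. We write $x\otimes y$ for the operator $z\mapsto(y\cdot z)x$.

For $j\in V_r$ and $s\neq r$, define
\[
w_{j,s}=\sum_{k\in V_s}a_{jk}^2,\qquad C_{j,s}=\sum_{k\in V_s}\e'\,\tM_{jk}^{(j)}\otimes\tM_{jk}^{(j)}.
\]
There are at most $NL$ such pairs $(j,s)$, and the $w_{j,s}$ sum to at most $N$. Hence
\begin{align}\label{eq:wsum}
\sum_{j,s}w_{j,s}^p\leq NL^{1-p},\qquad 0<p\leq1.
\end{align}
Let $\pi_{j,s}$ be the spectral projection of $C_{j,s}$ for the eigenvalues larger than $\theta^2w_{j,s}$. It is $\cG_{rs}$-measurable. Since $\Tr\,C_{j,s}\leq w_{j,s}$, its rank is at most $\theta^{-2}$. Define the array $\nu$ by
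\[
\nu_{jk}^{(j)}=(I-\pi_{j,s})\tM_{jk}^{(j)},\qquad k\in V_s,
\]
and by $\nu_{jk}=0$ for equal colors. Then
\begin{align}\label{eq:nu}
\|\nu\|^2=\sum_{j,s}\e\,\Tr\,(I-\pi_{j,s})C_{j,s}.
\end{align}
The next lemma says that the gradient at a typical vertex is nearly of low dimension.

\begin{lemma}\label{lem:rank}
For every coloring, $\|\nu\|^2\leq K\kappa N\theta$.
\end{lemma}

\begin{proof}
From the definitions, $\|\nu\|^2=(\nu,\tM)=(\nu,M)$, and $M=P_{1/D}m+P_{1/D}\Delta$. Apply \eqref{eq:subgrad} to each block $V_r\times V_s$, extended symmetrically. That inequality is preserved under averaging of $\Gamma$, so
\begin{align}\label{eq:rank1}
\|\nu\|^2\leq\|\nu\|\|\Delta\|+\sum_{r\neq s}\e\max_{y\in\{-1,1\}^{V_s}}\sum_{j\in V_r}|x_j(y)|,\qquad x_j(y)=\sum_{k\in V_s}a_{jk}\nu_{jk}y_k.
\end{align}
Fix $r\neq s$ and condition on $\cG_{rs}$ and $(Y_k)_{k\in V_s}$. Denote the conditional expectation by $\e''$. The functions $x_j$, $j\in V_r$, are now independent. Let $(\varepsilon_j)$ be new independent signs. Symmetrization and the contraction principle \cite[Theorem 4.12]{LT} give
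\begin{align}\label{eq:rank2}
\e''\max_y\sum_j|x_j(y)|\leq\max_y\sum_j\e''|x_j(y)|+K\,\e''\sum_{k\in V_s}\Bigl|\sum_{j\in V_r}\varepsilon_ja_{jk}\nu_{jk}\Bigr|.
\end{align}
The last term has expectation at most $K\sum_{k\in V_s}(\delta\sum_{j\in V_r}\e\nu_{jk}^2)^{1/2}$. Its sum over $r\neq s$ is therefore at most $K(NL\delta)^{1/2}\|\nu\|$.

For the first term, let $\widehat C_{j,s}=\sum_{k\in V_s}\tM_{jk}^{(j)}\otimes\tM_{jk}^{(j)}$. For every $y$,
\[
\e''x_j(y)^2=\Bigl|\sum_{k\in V_s}a_{jk}y_k\nu_{jk}^{(j)}\Bigr|^2
\leq w_{j,s}\bigl\|(I-\pi_{j,s})\widehat C_{j,s}(I-\pi_{j,s})\bigr\|_{\rm op}
\leq w_{j,s}\bigl(\theta^2w_{j,s}+\|\widehat C_{j,s}-C_{j,s}\|_{\HS}\bigr).
\]
Given $\cG_{rs}$, the summands of $\widehat C_{j,s}$ are independent, so
\[
\e'\|\widehat C_{j,s}-C_{j,s}\|_{\HS}^2\leq\sum_{k\in V_s}a_{jk}^4\leq\delta w_{j,s}.
\]
By \eqref{eq:wsum}, the first terms in \eqref{eq:rank2} contribute in total at most
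\[
\sum_{j,s}\bigl(\theta w_{j,s}+\delta^{1/4}w_{j,s}^{3/4}\bigr)\leq N\theta+N(\delta L)^{1/4}\leq2N\theta.
\]
Returning to \eqref{eq:rank1}, we get $\|\nu\|^2\leq K(N\theta+NL\delta+\|\Delta\|^2)$, and Lemma \ref{lem:lin} finishes the proof.
\end{proof}

We come to the main estimate.

\begin{lemma}\label{lem:step}
For every $A\in\cA$,
\[
\|\cU A\|_*\leq\|A\|_*+\eta\sqrt N\,\|A\|,\qquad\text{where }\ \eta^2=K\kappa D^{3/7}\delta^{1/7}.
\]
\end{lemma}

\begin{proof}
{\it Step 1: Choice of the coloring.} Color the vertices independently and uniformly. Consider a term in the Efron-Stein decomposition of $A_{jk}$ or $M_{jk}$. It involves a set $U$ of edges with $jk\notin U$, and at most one sign $\xi_i$. The projection either keeps this term or removes it. It keeps the term if $j$ and $k$ have different colors and no other vertex involved has one of these two colors. So the term is removed with probability at most $4(|U|+1)/L$. For $A$ we have $|U|+1\leq D$. For $M$, the semigroup multiplies the term by $e^{-|U|/D}$, and $(|U|+1)e^{-2|U|/D}\leq D$. We can therefore fix a coloring for which
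\begin{align}\label{eq:color}
\|A-\tA\|^2\leq\frac{8D}L\|A\|^2,\qquad\|M-\tM\|^2\leq\frac{8D}LN.
\end{align}
Let $Z$ be admissible. By \eqref{eq:adjoint}, \eqref{eq:color} and the first part of Lemma \ref{lem:T},
\begin{align}\label{eq:step1}
(\cU A,ZM)\leq\sum_{j\neq k}\e\bigl[\tA_{kj}\,T_j^{Z^j}\tM_{jk}\bigr]+K\sqrt{DN/L}\,\|A\|.
\end{align}

\smallskip
\noindent{\it Step 2: Averaging at $j$.} We replace $T_j^{Z^j}$ by operators that do not depend on any of the $Y$'s. Fix $j\in V_r$ and $s\neq r$. For a deterministic contraction $B$, let $\overline T^B$ be the contraction of $\cH_j$ given by $\varphi\mapsto\e[T_j^B\varphi\mid Y_j]$. Put
\[
G_{j,s}=\sum_{k\in V_s}\tA_{kj}^{(j)}\otimes\tM_{jk}^{(j)}.
\]
Among the operators $\overline T^B$, let $T_{j,s}$ be a $\cG_{rs}$-measurable maximizer of $T\mapsto\Tr(T^*\e'G_{j,s})$. It exists because this expression is linear in $B$, and $B$ ranges over a compact set of matrices. Integrating first in the variables at $j$, we find
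\begin{align*}
\sum_{k\in V_s}\e\bigl[\tA_{kj}\,T_j^{Z^j}\tM_{jk}\bigr]&=\e\,\Tr\bigl((\overline T^{Z^j})^*G_{j,s}\bigr)\\
&\leq\e\,\Tr\bigl(T_{j,s}^*\,\e'G_{j,s}\bigr)+\e\|G_{j,s}-\e'G_{j,s}\|_{\rm tr}.
\end{align*}
Define an array $b$ by $b_{kj}^{(j)}=T_{j,s}\tM_{jk}^{(j)}$ for $k\in V_s$, and by $b_{kj}=0$ for equal colors. Then the first terms on the right sum over $(j,s)$ to $(\tA,b)$.

To bound the second terms, write $\tM_{jk}^{(j)}=\pi_{j,s}\tM_{jk}^{(j)}+\nu_{jk}^{(j)}$. The first part contributes to $G_{j,s}-\e'G_{j,s}$ an operator of rank at most $\theta^{-2}$, whose trace norm is at most $\theta^{-1}$ times its Hilbert-Schmidt norm. Given $\cG_{rs}$, this operator is a sum of independent centered terms, and $|\tM_{jk}^{(j)}|^2\leq\delta$. Therefore
\[
\e\|G_{j,s}-\e'G_{j,s}\|_{\rm tr}\leq\theta^{-1}\Bigl(\delta\sum_{k\in V_s}\e\tA_{kj}^2\Bigr)^{1/2}+2\sum_{k\in V_s}\bigl(\e\tA_{kj}^2\bigr)^{1/2}\bigl(\e\nu_{jk}^2\bigr)^{1/2}.
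\]
Summing over $(j,s)$ gives at most $(\theta^{-1}\sqrt{NL\delta}+2\|\nu\|)\|A\|$. Since $\sqrt{L\delta}=\theta^3$, Lemma \ref{lem:rank} yields
\begin{align}\label{eq:step2}
\sum_{j\neq k}\e\bigl[\tA_{kj}\,T_j^{Z^j}\tM_{jk}\bigr]\leq(\tA,b)+K\sqrt{\kappa N\theta}\,\|A\|.
\end{align}
We also record a moment bound for $b$. Conditional expectations on sets of variables commute with the semigroup. Thus, as a function of $Y_j$, $\tM_{jk}$ has the form $P_{1/D}\varphi$ with $|\varphi|\leq a_{jk}$. Lemma \ref{lem:T} and Jensen's inequality give
\begin{align}\label{eq:bmoment}
\e'|b_{kj}|^3\leq K\kappa D^{1/2}a_{jk}^3.
\end{align}

\smallskip
\noindent{\it Step 3: Averaging at $k$.} We show that $b$ is close to $\widehat Z\tM$ for some admissible $\widehat Z$. Fix $k\in V_s$ and $r\neq s$, and abbreviate
\[
\mu_j=\tM_{kj}^{(k)},\qquad b_j=b_{kj}^{(k)}\quad(j\in V_r),\qquad\pi=\pi_{k,r}.
\]
Given $\cG_{rs}$, the pair $(\mu_j,b_j)\in\cH_k^2$ is a function of $Y_j$, so these pairs are independent. For $\varphi\in\cH_k$, the function $b_j\cdot\varphi$ of $Y_j$ is the image of the function $\mu_j\cdot\varphi$ under the contraction $T_{j,s}$. Hence $\e'(b_j\cdot\varphi)^2\leq\e'(\mu_j\cdot\varphi)^2$, and so
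\begin{align}\label{eq:dom}
\sum_{j\in V_r}\e'\,b_j\otimes b_j\preceq\sum_{j\in V_r}\e'\,\mu_j\otimes\mu_j=C_{k,r}.
\end{align}
Let $R_j=\pi b_j\otimes\pi b_j-\pi\mu_j\otimes\pi\mu_j$. Apply Lemma \ref{lem:douglas} to the matrices with rows $\pi\mu_j$ and $\pi b_j$, written in an orthonormal basis of the range of $\pi$. It gives a contraction $Z^{k,r}$ indexed by $V_r$, measurable with respect to $\cG_{rs}$ and $(Y_j)_{j\in V_r}$, such that
\[
\sum_{j\in V_r}\Bigl|\pi\Bigl(b_j-\sum_{l\in V_r}Z^{k,r}_{jl}\mu_l\Bigr)\Bigr|^2\leq\Tr\Bigl(\sum_jR_j\Bigr)_+\leq\theta^{-1}\Bigl\|\sum_j(R_j-\e'R_j)\Bigr\|_{\HS}.
\]
The second inequality uses that $\sum_j\e'R_j\preceq0$ by \eqref{eq:dom}, and that $\pi$ has rank at most $\theta^{-2}$. By symmetrization and \eqref{eq:bmoment},
\begin{align*}
\e'\Bigl\|\sum_j(R_j-\e'R_j)\Bigr\|_{\HS}&\leq2\,\e'\Bigl(\sum_j\|R_j\|_{\HS}^2\Bigr)^{1/2}\leq2\Bigl(\sum_j\e'\|R_j\|_{\HS}^{3/2}\Bigr)^{2/3}\\
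&\leq K\kappa D^{1/3}\delta^{1/3}w_{k,r}^{2/3}.
\end{align*}
On the orthogonal complement of the range of $\pi$, \eqref{eq:dom} and $\|Z^{k,r}\|_{\rm op}\leq1$ give
\[
\e'\sum_{j\in V_r}\Bigl|(I-\pi)\Bigl(b_j-\sum_{l\in V_r}Z^{k,r}_{jl}\mu_l\Bigr)\Bigr|^2\leq4\,\Tr\,(I-\pi)C_{k,r}.
\]
Let $\widehat Z^k$ be block diagonal, with the block $Z^{k,r}$ on $V_r$ for $r\neq s$ and the zero block on $V_s\setminus\{k\}$. No block depends on the variables at $k$, so $\widehat Z$ is admissible. Summing the last estimates over $(k,r)$ and using \eqref{eq:wsum}, \eqref{eq:nu} and Lemma \ref{lem:rank}, we get
\[
\|b-\widehat Z\tM\|^2\leq K\kappa D^{1/3}\theta^{-1}N(\delta L)^{1/3}+4\|\nu\|^2\leq K\kappa D^{1/3}N\theta.
\]
Together with \eqref{eq:color}, this implies
\begin{align}\label{eq:step3}
(\tA,b)\leq(A,\widehat ZM)+K\Bigl(\sqrt{D/L}+\sqrt{\kappa D^{1/3}\theta}\Bigr)\sqrt N\,\|A\|.
\end{align}
Here $(A,\widehat ZM)\leq\|A\|_*$. By the choice of $L$, both $D/L$ and $D^{1/3}\theta$ are at most $KD^{3/7}\delta^{1/7}$. Combining \eqref{eq:step1}, \eqref{eq:step2} and \eqref{eq:step3}, and taking the supremum over $Z$, proves the lemma.
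\end{proof}

We now play this estimate against the recurrence of the walk.

\begin{lemma}\label{lem:spec}
For every integer $1\leq D\leq\delta^{-1/2}$,
\[
W_D\leq KD\Lambda_D+K\kappa ND^{31/7}\delta^{1/7}.
\]
\end{lemma}

\begin{proof}
Let $A\in\cA$ have the coefficients $c_S(j,k)=\widehat F(S)\xi_j$. Then $\|A\|^2=2W_D$. If $Z$ is admissible, neither $Z^j$ nor $M$ depends on $\xi_j$, so integration in $\xi_j$ shows that $\|A\|_*=0$. By Lemma \ref{lem:step} and induction,
\[
\|\cU^nA\|_*\leq n\eta\sqrt{2NW_D},\qquad n\geq0.
\]
The diagonal matrices $Z^j=\mathrm{diag}(\xi_k)_{k\neq j}$ form an admissible family. Consequently,
\begin{align}\label{eq:upper}
I_n:=\sum_{j\neq k}\e\bigl[(\cU^nA)_{jk}\,\xi_kM_{jk}\bigr]\leq n\eta\sqrt{2NW_D}.
\end{align}

To compute $I_n$, fix $S$ with $1\leq|S|\leq D$ and consider the following walk on $S$, whose law we denote by $\mathbf P_S$. The pair $(X_0,X_{-1})$ is uniform on the $2|S|$ oriented edges. The vertex $X_{n+1}$ is uniform among the neighbors of $X_n$ other than $X_{n-1}$, except that $X_{n+1}=X_{n-1}$ when $X_n$ is a leaf. The chain of oriented edges has a doubly stochastic transition matrix, so the walk is stationary. By \eqref{eq:walk}, the coefficient of $\cU^nA$ at $(S,j,k)$ is
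\[
\widehat F(S)\sum_{i}\xi_i\,\mathbf P_S\bigl(X_n=i,\text{ no leaf among }X_0,\ldots,X_{n-1}\,\big|\,X_0=j,\ X_{-1}=k\bigr).
\]
Also, $\e M_{jk}\chi_{S\setminus\{jk\}}=e^{-(|S|-1)/D}\widehat F(S)$ when $jk\in S$. It follows that
\[
I_n=\sum_{1\leq|S|\leq D}2|S|\,e^{-(|S|-1)/D}\widehat F(S)^2\,\mathbf P_S\bigl(X_n=X_{-1},\text{ no leaf among }X_0,\ldots,X_{n-1}\bigr).
\]

The events $E_i=\{X_i\notin\{X_{i+1},\ldots,X_{i+4D}\}\}$ all have the same probability. Among $0\leq i\leq4D$, the vertices $X_i$ for which $E_i$ occurs are distinct, so there are at most $2D$ of them. Hence $\mathbf P_S(E_i)\leq1/2$. In other words, with probability at least $1/2$ we have $X_n=X_{-1}$ for some $0\leq n<4D$. Each $X_n$ is a leaf with probability $\ell(S)/(2|S|)$. Therefore
\[
\sum_{n=0}^{4D-1}I_n\geq\sum_{1\leq|S|\leq D}e^{-(|S|-1)/D}\widehat F(S)^2\bigl(|S|-4D\ell(S)\bigr)\geq e^{-1}W_D-4D\Lambda_D.
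\]
Comparing with \eqref{eq:upper} gives $e^{-1}W_D\leq4D\Lambda_D+8D^2\eta\sqrt{2NW_D}$. Thus $W_D\leq KD\Lambda_D+KD^4\eta^2N$, as claimed.
\end{proof}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec:proof}

From now on, take $D=\lfloor\delta^{-1/40}\rfloor$. We will show that in the setting of either theorem,
\begin{align}\label{eq:leaves}
\Lambda_D\leq K\kappa ND\delta^{1/6}.
\end{align}
Assume this for the moment. Since $1/7-31/280=9/280>1/40$, Lemma \ref{lem:spec} gives
\begin{align}\label{eq:W}
W_D\leq K\kappa ND^{31/7}\delta^{1/7}\leq K\kappa N\delta^{1/40}.
\end{align}
The orthogonal projection on the span of the $\chi_S$ is $\prod_e(I-\Pi_e)$. So the part of $F$ orthogonal to this span has second moment at most $\sum_e\e(\Pi_eF)^2$. Moreover, $\sum_S|S|\widehat F(S)^2\leq\sum_e\e(\partial_eF)^2\leq N/2$. By Lemma \ref{lem:lin} and \eqref{eq:W},
\[
\Var(F)\leq W_D+\frac N{2D}+\sum_e\e(\Pi_eF)^2\leq K\kappa N\delta^{1/40}.
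\]
It remains to prove \eqref{eq:leaves}.

\medskip

\noindent{\bf Symmetric Case:} In Theorem \ref{thm2}, changing the signs of all the $h_{kj}$ at one vertex $k$ preserves $F$ and the law of $h$. It multiplies $\chi_S$ by $(-1)^{d_S(k)}$. Hence $\widehat F(S)=0$ whenever $S$ has a leaf, and $\Lambda_D=0$.

\medskip

\noindent{\bf General Case:} Let $F=F_N(\beta)$, with arbitrary disorder satisfying \eqref{eq:moments}. Take a new coloring $V_1,\ldots,V_{4D}$. Call a leaf of $S$ \emph{good} if no other vertex of $S$ has its color, and define the array
\[
u_{kj}=\sum\widehat F(S)\,\chi_{S\setminus\{kj\}},
\]
where the sum is over the $S\ni kj$ with $|S|\leq D$ in which $k$ is a good leaf. Under a uniformly random coloring, each leaf is good with probability at least $1/2$. We can therefore fix the coloring so that $\|u\|^2\geq\Lambda_D/2$.

If $k\in V_r$, then $u_{kj}$ depends only on the edges disjoint from $V_r$, and it vanishes for $j\in V_r$. Let $u^r\in\R^{\binom N2}$ have the entry $u_{kj}$ on each edge $kj$ with $k\in V_r$ and $j\notin V_r$, and zero on all other edges. By orthogonality and convexity,
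\begin{align}\label{eq:leaf1}
\|u\|^2=\sum_r\sum_e\e\,u_e^r\,\partial_eF\leq\|u\|\|\Delta\|+\sum_r\e\bigl[F(h+u^r)-F(h)\bigr].
\end{align}

Fix $r$ and condition on the edges disjoint from $V_r$, so that $u^r$ is deterministic. Let $g^r$ be obtained from $h$ by replacing the entries on the edges that meet $V_r$ with independent standard Gaussian variables. We compare $h$ and $g^r$ by the Lindeberg method, as in \cite{CH}. Put $\beta_0=\delta^{-1/6}$. The free energy at inverse temperature $\min(\beta,\beta_0)$ differs from $F$ by at most $N/\beta_0$ everywhere, and its third derivative in $h_e$ is bounded by $K\beta_0^2a_e^3$. Replacing the entries one at a time gives, for every deterministic $x$,
\[
\bigl|\e F(h+x)-\e F(g^r+x)\bigr|\leq\frac{2N}{\beta_0}+K\kappa\beta_0^2\sum_{e\cap V_r\neq\emptyset}a_e^3=:\epsilon_r,
\]
and $\sum_r\epsilon_r\leq K\kappa ND\delta^{1/6}$.

Next, pass from $g^r$ to $g^r+u^r$ by adding the shifts $(u_{kj})_j$ for one vertex $k\in V_r$ at a time. The earlier shifts do not touch the edges at $k$. With all other entries fixed, $F$ is a function $\psi$ of the standard Gaussian vector $g=(g^r_{kj})_{j\neq k}$. It is even by gauge invariance, and it is $1$-Lipschitz by \eqref{eq:weights}. The function $x\mapsto\e\psi(g+x)$ is thus even. Its second derivative in a unit direction $v$ equals $\e\,(v\cdot g)\,(v\cdot\nabla\psi)(g+x)\leq1$, where $\nabla\psi$ is the usual gradient. Hence $\e\psi(g+x)-\e\psi(g)\leq|x|^2/2$, and summing over $k$ gives
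\[
\e F(g^r+u^r)-\e F(g^r)\leq\frac12\sum_e(u_e^r)^2.
\]
We remove the conditioning and insert these bounds in \eqref{eq:leaf1} to obtain
\[
\|u\|^2\leq\|u\|\|\Delta\|+\frac12\|u\|^2+2\sum_r\epsilon_r.
\]
By Lemma \ref{lem:lin}, $\|u\|^2\leq K\kappa ND\delta^{1/6}$. This proves \eqref{eq:leaves}, and with it Theorems \ref{thm1} and \ref{thm2}.\qed

\section{Proof of Theorem \ref{thm3}}

Let $F=F_N(\beta)$ and $D=\lfloor\delta^{-1/40}\rfloor$. The Gibbs averages $m_{jk}=a_{jk}\la\sigma_j\sigma_k\ra$ form a subgradient of $F$, also when $\beta=\infty$. Since $\sigma$ and $\tau$ are independent given the two disorders,
\[
\frac N2\,\e\la Q(\sigma,\tau)\ra_t=\sum_e\e\,m_eP_tm_e=\sum_e\e(P_{t/2}m_e)^2.
\]
This is nonnegative, and it is at most $2\sum_e\e(P_{t/2}\partial_eF)^2+2\sum_e\e\Delta_e^2$. For disjoint sets $S,U$ of pairs, let
\[
F_{S,U}=\prod_{e\in S}\partial_e^*\partial_e\prod_{e\in U}\Pi_e\prod_{e\notin S\cup U}\e_e\,F.
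\]
These components are orthogonal and sum to $F$, and $F_{S,\emptyset}=\widehat F(S)\chi_S$. Therefore
\[
\sum_e\e(P_{t/2}\partial_eF)^2=\sum_{S,U}|S|\,e^{-t(|S|+|U|-1)}\,\e F_{S,U}^2.
\]
The terms with $|S|\leq D$ and $U=\emptyset$ contribute at most $W_D$. Those with $|S|\leq D$ and $U\neq\emptyset$ contribute at most $D\sum_e\e(\Pi_eF)^2$. Those with $|S|>D$ contribute at most $e^{-tD}\sum_e\e(\partial_eF)^2\leq e^{-tD}N/2$. By \eqref{eq:W} and Lemma \ref{lem:lin},
\[
\e\la Q(\sigma,\tau)\ra_t\leq K\kappa\bigl(\delta^{1/40}+D\delta^{1/4}\bigr)+2e^{-tD}.
\]
The theorem follows because $\delta^{-1/40}/2\leq D\leq\delta^{-1/40}$.\qed

\end{document}
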